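\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title{Fano manifolds with transcendental stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability threshold $\delta(X)$ of an $n$-dimensional Fano manifold $X$ is known to be rational when it is less than $(n+1)/n$. We show that in general it need not even be algebraic. In every sufficiently large dimension we construct a K\"ahler--Einstein Fano manifold whose stability threshold is a non-constant fractional linear function of $\log 2$ with rational coefficients. The manifolds are double covers of toric varieties. We compute their thresholds exactly and exhibit a divisorial minimizer.
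\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a complex Fano manifold of dimension $n$. Its stability threshold, or $\delta$-invariant, is
\begin{align}\label{delta}
\delta(X)=\inf_v\frac{A_X(v)}{S_{-K_X}(v)},
\end{align}
where $v$ runs over the divisorial valuations of $\CC(X)$, $A_X$ is the log discrepancy and $S_{-K_X}$ is the expected order of vanishing. It was introduced by Fujita--Odaka \cite{FO}, and the description \eqref{delta} is due to Blum--Jonsson \cite{BJ}. By these works $X$ is K-semistable exactly when $\delta(X)\geq1$, and uniformly K-stable exactly when $\delta(X)>1$. In the latter case $X$ carries a K\"ahler--Einstein metric (cf. \cite{BBJ}). We refer to \cite{XZ-problems} for a recent account of the subject.

The value of $\delta(X)$ also has an analytic meaning. Berman--Boucksom--Jonsson \cite{BBJ} and Cheltsov--Rubinstein--Zhang \cite{CRZ} identified $\min\{\delta(X),1\}$ with the greatest Ricci lower bound. Zhang \cite{Zhang} proved that $\delta(X)$ itself is the optimal Moser--Trudinger exponent:
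\begin{align}\label{MT}
\delta(X)=\sup\Big\{\lambda>0\ \Big|\ \sup_\varphi\int_Xe^{-\lambda(\varphi-\mathcal E(\varphi))}\omega^n<\infty\Big\}.
\end{align}
Here $\omega\in2\pi c_1(X)$ is a K\"ahler form, $\varphi$ runs over its K\"ahler potentials, and $\mathcal E$ is the normalized Monge--Amp\`ere energy.

A basic question is whether $\delta(X)$ is always rational. Blum--Liu--Zhou \cite{BLZ} related this, for $\delta(X)\leq1$, to the existence of optimal degenerations. The strongest positive answer comes from the finite generation theorem of Liu--Xu--Zhuang.

\begin{theo}\label{LXZ}\cite[Theorem 1.2]{LXZ}
If $\delta(X)<\frac{n+1}n$, then the infimum in \eqref{delta} is attained and $\delta(X)\in\QQ$.
\end{theo}

Much less is known above this bound. Abban--Zhuang \cite{AZ} found that the local threshold at a point of a smooth cubic surface can be a quadratic irrational. The global threshold of such a surface is nevertheless $\frac32$ or $\frac{27}{17}$, because other points are worse. This illustrates the difficulty. Valuations with irrational invariants are not rare, but one has to show that such a valuation beats all the others. To our knowledge, no Fano manifold with irrational stability threshold was known.

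In this paper we answer the question negatively, in a strong form.

\begin{theo}\label{main}
For every $n\geq10^8+502$ there is a Fano manifold $X$ of dimension $n$ such that
$$2<\delta(X)<3\quad\text{and}\quad\delta(X)=\frac1{a+b\log2}\quad\text{with }a,b\in\QQ,\ b>0.$$
In particular $\delta(X)$ is transcendental. The infimum in \eqref{delta} is attained by a divisorial valuation.
\end{theo}

The exact value is given in Theorem \ref{exact}. We have not tried to make the dimension small. Together with \eqref{MT} we obtain

\begin{coro}
There are K\"ahler--Einstein Fano manifolds whose optimal Moser--Trudinger exponent is transcendental.
\end{coro}

Let us describe the construction. The number $\log2$ comes from the circular nef cone of the square of an elliptic curve. Cutkosky \cite{Cut} used this cone to produce irrational asymptotic invariants, and K\"uronya--Lozovanu--Maclean \cite{KLM} used it to produce transcendental volumes. We place the abelian surface in a product $\Pi$ of two large projective spaces, where it defines a valuation $v_0$ with transcendental $S$-invariant.

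The main task is to force a minimizer of \eqref{delta} to involve $v_0$. We build $X$ as a fibration over $\PP^2\times\Pi$ on which $-K_X$ is very small in every direction except that of $\PP^2$. Wherever the fibration is smooth, the local threshold is then governed by $\PP^2$, and is close to $3$. Over one point of $\PP^2$ we let the discriminant vanish to high order along $v_0$. This lowers the threshold by a small amount which depends on $S(v_0)$. To show that no valuation does better, we prove by Wronskians an upper bound for $S$ that is exact at $v_0$ and grows slowly away from it.

Section 2 collects what we need on thresholds and on orders of differential forms. In Section 3 we bound weights in polynomial extensions and on double covers. Section 4 studies the valuation $v_0$. The manifold $X$ is constructed in Section 5, and its threshold is computed in Section 6. The Appendix checks the numerical inequalities.

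\section{Preliminaries}

We work over $\CC$. A divisorial valuation is a positive rational multiple of $\ord_F$, for a prime divisor $F$ on a smooth model of the function field. Its centre on a projective model is regarded as a closed subvariety.

\subsection{Weights and thresholds}
Let $v$ be a valuation and $V$ a finite-dimensional space of rational functions. We set
$$\wt_v(V)=\max\Big\{\sum_iv(\phi_i)\ \Big|\ (\phi_i)\text{ is a basis of }V\Big\}.$$
The maximum is attained by every basis compatible with the filtration defined by $v$. We often use the fact that any two filtrations of $V$ have a common compatible basis. Sections of a line bundle are viewed as functions through a trivialization at a point of the centre of $v$.

For an ample line bundle $L$ on a projective manifold, put
$$S_{L,k}(v)=\frac{\wt_v(H^0(kL))}{k\,h^0(kL)},\qquad S_L(v)=\lim_{k\to\infty}S_{L,k}(v).$$
By \cite[Corollary 3.6]{BJ}, for every $\epsilon>0$ there is a $k_0$ such that
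\begin{align}\label{uniform}
S_{L,k}(v)\leq(1+\epsilon)S_L(v)\quad\text{for all $k\geq k_0$ and all divisorial $v$.}
\end{align}

\subsection{Flags}
The following is a local form of the estimate of Abban--Zhuang \cite[Section 3]{AZ}. We recall their argument.

\begin{lem}\label{flag}
Let $x_1,\dots,x_n$ be regular parameters at a smooth closed point $x$, and let $\nu$ be the associated lexicographic valuation, whose first component is $\ord_{x_1}$. For finite-dimensional subspaces $V_1,\dots,V_p\subset\OO_x$ put
$$N_j=\sum_i\sum_{\gamma\in\nu(V_i\setminus0)}\gamma_j.$$
If $N>0$ and $N\geq\max_jN_j$, then $\sum_i\wt_v(V_i)\leq N\cdot A(v)$ for every divisorial $v$ whose centre contains $x$.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. Choose bases of the $V_i$ compatible with both $v$ and $\ord_{x_1}$. The product of all their elements is $x_1^{N_1}F$, and $F|_{\{x_1=0\}}$ is a product of bases of the graded pieces for $\ord_{x_1}$. By induction its log canonical threshold at $x$ is at least $1/N$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the divisor $\{x_1=0\}+\frac1N\{F=0\}$ is log canonical at $x$. Hence $v(x_1^{N_1}F)\leq Nv(x_1)+v(F)\leq N\cdot A(v)$.
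\end{proof}

\subsection{Logarithmic orders}
Let $v=c\cdot\ord_F$ be a divisorial valuation of a function field $K$. For a rational $p$-form $\alpha$, let $v(\alpha)$ be $c$ times its order as a section of $\Omega^p(\log F)$ at the generic point of $F$. For polyvector fields we use $\wedge^pT(-\log F)$ in the same way. For the trivial valuation all nonzero forms and fields have order $0$. For a function $\phi$ and a derivation $\eta$ one has
\begin{align}\label{orders}
v(d\phi)\geq v(\phi),\quad v(\alpha\wedge\alpha')\geq v(\alpha)+v(\alpha'),\quad v(\eta\phi)\geq v(\eta)+v(\phi).
\end{align}

Let $K'\subset K$ be a subfield containing $\CC$. The restriction of $v$ to $K'$ is divisorial or trivial (cf. \cite[Lemma 4.1]{BHJ}). A nonzero top form $\omega'$ of $K'$ has the same order in $K'$ as in $K$. Indeed, a generator of the logarithmic top forms of $K'$ is $d\log\pi\wedge dt_1\wedge\dots\wedge dt_e$, where $\pi$ is a uniformizer and the residues of the $t_i$ are a transcendence basis. These residues stay algebraically independent on $F$, so this form has order $0$ in $K$. In the trivial case one omits $d\log\pi$.

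For a transcendence basis $y=(y_1,\dots,y_m)$ of $K$ over $K'$ we define the relative log discrepancy
$$a_v(y)=v(\omega'\wedge dy_1\wedge\dots\wedge dy_m)-v(\omega').$$
By the previous paragraph it is additive in towers of fields. If $K'=\CC$ and the $y_i$ are local coordinates at a point of the centre, then $a_v(y)=A(v)$. Let $\partial_1,\dots,\partial_m$ be the derivations over $K'$ dual to $y$. Contracting them with $\omega'\wedge dy_1\wedge\dots\wedge dy_m$ and using \eqref{orders}, we get
\begin{equation}\label{fields}
\begin{gathered}
v(\partial_1\wedge\dots\wedge\partial_m)=-a_v(y),\qquad a_v(y)\geq\sum_jv(y_j),\\
v(\partial_i)\geq\sum_{j\neq i}v(y_j)-a_v(y).
\end{gathered}
\end{equation}

\subsection*{Notations} The following are fixed for the rest of the paper.
\begin{itemize}
\item $M=250$, $\Pi=\PP^M\times\PP^M$ and $\Sigma=\PP^2\times\Pi$.
\item $o=[1:0:0]$ is a point of the first factor of $\Sigma$, whose homogeneous coordinates are $s_0,s_1,s_2$.
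\item In each factor of $\Pi$ we fix a plane, cut out by $M-2$ of the homogeneous coordinates. These coordinates are called $u$ and $u'$, and $\Pi_0\subset\Pi$ is the product of the two planes.
\item $E$ is a smooth plane cubic, with equations $f$ and $f'$ in the two planes.
\item $Y=E\times E\subset\Pi_0$, and $\Delta\subset Y$ is the diagonal.
\end{itemize}

\section{Weights in polynomial extensions and on double covers}

\subsection{Polynomial extensions}
As in Zhuang's proof of the product theorem \cite{Zhuang}, we filter a space of sections by the restriction of the valuation to the base. We then compare the weights with a Wronskian.

\begin{lem}\label{group}
Let $v$ be a divisorial or trivial valuation of $K'$, and let $V'\subset K'$ be a finite-dimensional subspace. Then $V'$ has a $v$-compatible basis $\phi_1,\phi_2,\dots$ with the following property. Let $U$ be a vector space of dimension $p$, and let $G_1,\dots,G_p\in\sum_{i'\geq i}\phi_{i'}\otimes U$ be elements whose $\phi_i$-components form a basis of $U$. Then their determinant in a basis of $U$ is nonzero and has value $p\,v(\phi_i)$.
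\end{lem}

\begin{proof}
Take a lexicographic valuation $\nu$ at a closed point of a smooth model. If $v$ is nontrivial, take it so that its first component is proportional to $v$. Choose the basis with $\nu(\phi_1)<\nu(\phi_2)<\cdots$. It is compatible with $v$, and the determinant is $\phi_i^p(c+\psi)$ with $c\in\CC^*$ and $\nu(\psi)>0$.
\end{proof}

\begin{prop}\label{poly}
Let $v$ be a divisorial or trivial valuation of $K=K'(y_1,\dots,y_m)$, where the $y_i$ are indeterminates. Let $P_j$ be the space of forms of degree $j$ in $y$, and put $p_j=\dim P_j$. Let $V_0,\dots,V_J\subset K'$ be subspaces of finite and non-increasing dimensions, and put $V=\bigoplus_jV_j\cdot P_j$. Then
\begin{align}\label{poly-eq}
\wt_v(V)\leq\sum_jp_j\Big(\wt_v(V_j)+\frac jm\,a_v(y)\dim V_j\Big).
\end{align}
\end{prop}

\begin{proof}
We may assume that $v$ is nontrivial. Let $(\phi_{j,i})_i$ be the basis of $V_j$ given by Lemma \ref{group}. Filter $V$ by the degree in $y$, and filter the graded piece of degree $j$ by the subspaces $\sum_{i'\geq i}\phi_{j,i'}P_j$. Choose a basis of $V$ compatible with this filtration and with $v$. It splits into groups indexed by $(j,i)$. The group $(j,i)$ consists of $p_j$ polynomials of degree $j$, and the determinant of their top degree parts has value $p_jv(\phi_{j,i})$.

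Fix $i$. Since the dimensions do not increase, the groups $(j,i)$ exist exactly for $j$ in some range $0\leq j\leq e$. Let $\mathcal B$ be their union, and put
$$\mathcal W=\det(\partial^\alpha G)_{|\alpha|\leq e,\ G\in\mathcal B}.$$
This matrix is block triangular, so $v(\mathcal W)=\sum_{j\leq e}p_jv(\phi_{j,i})$.

The derivations over $K'$ of order at least $0$ form a direct summand of the lattice of logarithmic vector fields. Let $\eta_1,\dots,\eta_m$ be a basis of this summand, and write $\partial=R\eta$ with a matrix $R$ over $K$. By \eqref{fields}, $v(\det R)=-a_v(y)$. The ordered monomials $\eta^\alpha$ with $|\alpha|\leq e$ span the same $K$-space of operators as the $\partial^\alpha$. The transition matrix is block triangular with blocks ${\rm Sym}^jR$. Therefore
$$\mathcal W=(\det R)^{\sum_{j\leq e}jp_j/m}\det(\eta^\alpha G).$$
As $v(\eta^\alpha G)\geq v(G)$, we obtain
$$\sum_{G\in\mathcal B}v(G)\leq\sum_{j\leq e}p_j\Big(v(\phi_{j,i})+\frac jm\,a_v(y)\Big).$$
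Summing over $i$ gives \eqref{poly-eq}.
\end{proof}

After division by $\dim V$, the coefficient of $a_v(y)$ in \eqref{poly-eq} is the mean exponent of one variable $y_i$ in $V$.

\subsection{Double covers}
Let $\pi:X\to T$ be a double cover of projective manifolds, branched along a smooth divisor $B\in|2N|$, where $N$ is an effective divisor. Let $\iota$ be the involution and $L$ an ample line bundle on $T$. Then
\begin{align}\label{eigen}
H^0(X,k\pi^*L)=H^0(T,kL)\oplus\zeta\cdot H^0(T,kL-N),
\end{align}
where $\zeta^2$ is the equation of $B$. If a divisorial valuation $w$ of $X$ restricts to $W$ on $T$, then $A_X(w)=A_T(W)-\frac12W(B)$, by the proof of \cite[Proposition 5.20]{KM}.

Cancellation between the two summands of \eqref{eigen} can make $S_{\pi^*L}(w)$ larger than $S_L(W)$. The next proposition shows that this does not affect thresholds along the ramification divisor. Its proof adds two filtrations, following Xu--Zhuang \cite{XZ}.

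\begin{prop}\label{cover}
Let $Z$ be a subvariety of the ramification divisor, and let $c>0$. Suppose that $A_T(W)-\frac12W(B)\geq c\,S_L(W)$ for every divisorial $W$ with centre $\pi(Z)$. Then $A_X(w)\geq c\,S_{\pi^*L}(w)$ for every divisorial $w$ with centre $Z$.
\end{prop}

\begin{proof}
Normalize $w$ to have value group $\mathbb Z$, and put $A=A_X(w)$. The valuation $\iota w$ has the same centre and the same log discrepancy. Let $\mathfrak p_i$ and $\mathfrak q_i$ be the valuation ideals of $w$ and $\iota w$ in the local ring $(\OO,\mathfrak m)$ at the generic point of $Z$, and put
$$\mathfrak c_\lambda=\sum_{i=0}^\lambda\mathfrak p_i\cap\mathfrak q_{\lambda-i}.$$
These ideals are $\mathfrak m$-primary for $\lambda>0$, and $\mathfrak c_\lambda\mathfrak c_{\lambda'}\subset\mathfrak c_{\lambda+\lambda'}$.

Fix $k\gg0$ and put $R_k=H^0(X,k\pi^*L)$. Let $\mathcal G^\lambda\subset R_k$ be spanned by the sections $\phi$ with $w(\phi)+\iota w(\phi)\geq\lambda$. A basis compatible with $w$ and $\iota w$ shows that the sum of the jumping numbers of $\mathcal G$ is $\Lambda=2\wt_w(R_k)$. Since $\mathcal G$ is $\iota$-invariant, it also has a compatible basis of eigenvectors of $\iota$. The product $F$ of this second basis lies in $\mathfrak c_\Lambda$.

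Put $t=2A/\Lambda$. The summation formula for multiplier ideals \cite{Takagi, JM} reads
$$\mathcal J(\mathfrak c_\Lambda^t)=\sum_{t_0+\dots+t_\Lambda=t}\mathcal J\Big(\prod_i(\mathfrak p_i\cap\mathfrak q_{\Lambda-i})^{t_i}\Big).$$
In each term $\sum it_i\geq A$ or $\sum(\Lambda-i)t_i\geq A$. Testing with $w$ or $\iota w$, we see that each term lies in $\mathfrak m$. Hence there is a divisorial $w'$ with centre $Z$ such that
$$A_X(w')\leq t\,w'(\mathfrak c_\Lambda)\leq t\,w'(F).$$

Let $W$ be the restriction of $w'$ to $T$. Since $B$ is smooth, $w'(\zeta)=\frac12W(B)\leq A_X(w')$. Since $N$ is effective, $\wt_W(H^0(T,kL-N))\leq\wt_W(H^0(T,kL))$. By \eqref{eigen}, \eqref{uniform} and the hypothesis,
$$w'(F)\leq h^0(T,kL)\Big(\frac{2k(1+\epsilon)}c+1\Big)A_X(w').$$
It follows that $\wt_w(R_k)\leq A\,h^0(T,kL)\big(2k(1+\epsilon)/c+1\big)$. Now $\dim R_k/h^0(T,kL)\to2$. Let $k\to\infty$ and then $\epsilon\to0$.
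\end{proof}

\section{A valuation with transcendental $S$-invariant}

Near each point of $\Delta$ we choose \'etale coordinates $x_1,\dots,x_{2M}$ on $\Pi$ as follows. We dehomogenize by coordinates of the two planes. The functions $x_1,\dots,x_4$ are pulled back from $\Pi_0$ by the linear projections. Here $x_3=f$, $x_4=f'$, the function $x_2$ cuts out $\Delta$ in $Y$, and $x_1$ restricts to a coordinate on $\Delta$. The remaining $x_i$ are $u$ and $u'$. We give the coordinates the weights
$$(w_1,\dots,w_{2M})=(0,1,9,9,\dots,9).$$
The monomials of weight at least $\lambda$ generate the globally defined ideal
$$\mathfrak a_\lambda=\sum_{i\geq0}I_Y^i\,I_\Delta^{(\lambda-9i)_+}.$$
These are the valuation ideals of a divisorial valuation $v_0$ of $\Pi$ with centre $\Delta$. We use the same symbols for the corresponding valuation and ideals on $\Pi_0$. Put
$$A_0=A_\Pi(v_0)=18M-17,\qquad S_0=S_{\OO(1,1)}(v_0).$$
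We write $\sigma_b=b\,S_{\OO(1,1),b}(v_0)$ for the mean weight of $H^0(\Pi,\OO(b,b))$.

\subsection{The value of $S_0$}
For $k=(k_1,k_2)\in\mathbb N^2$ put $U_k=H^0(\Pi_0,\OO(k))$ and
$$\tau(k)=\frac{3k_1k_2}{k_1+k_2},\qquad\tau(0)=0.$$
On the abelian surface $Y$ the class $\OO(k)(-\lambda\Delta)$ has square $18k_1k_2-6\lambda(k_1+k_2)$. It has no sections for $\lambda>\tau(k)$. For $0\leq\lambda<\tau(k)$ it is ample, and
\begin{align}\label{RR}
h^0(Y,\OO(k)(-\lambda\Delta))=9k_1k_2\big(1-\lambda/\tau(k)\big).
\end{align}

\begin{lem}\label{lift}
For every integer $\lambda$ with $0<\lambda<\tau(k)$, the restriction map
$$H^0(\Pi_0,\mathfrak a_\lambda(k))\to H^0(Y,\OO(k)(-\lambda\Delta))$$
is surjective.
\end{lem}

\begin{proof}
Put $\mathcal I_i=\mathfrak a_\lambda\cap I_Y^i$. We must show that $H^1(\mathcal I_1(k))=0$. The local monomial description gives
\begin{align}\label{graded}
(\mathcal I_i/\mathcal I_{i+1})(k)=\bigoplus_{i_1+i_2=i}\OO_Y(k_1-3i_1,k_2-3i_2)\big(-(\lambda-9i)_+\Delta\big).
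\end{align}
Suppose $9i<\lambda$. Since $\tau(k)\leq3\min(k_1,k_2)$, both $k_1-3i_1$ and $k_2-3i_2$ are positive. The partial derivatives of $\tau$ lie in $[0,3]$, so
$$\lambda-9i<\tau(k)-9i\leq\tau(k_1-3i_1,k_2-3i_2).$$
Thus the summands in \eqref{graded} are ample and have no $H^1$.

For $i=\lceil\lambda/9\rceil$ we have $\mathcal I_i=I_Y^i$. This ideal has the resolution
$$0\to\bigoplus_{i_1+i_2=i-1}\OO(-3i_1-3,-3i_2-3)\to\bigoplus_{i_1+i_2=i}\OO(-3i_1,-3i_2)\to I_Y^i\to0.$$
As $3i<\min(k_1,k_2)+3$, all degrees are at least $-2$ after twisting by $\OO(k)$. Such line bundles on $\Pi_0$ have no higher cohomology. Hence $H^1(I_Y^i(k))=0$, and the lemma follows.
\end{proof}

\begin{prop}\label{log2}
We have
\begin{align}\label{S0}
S_0=\frac{18M-30}{M+1}+\frac32M^2(M-1)^2\int_0^1\!\!\int_0^1\frac{x^2y^2(1-x)^{M-2}(1-y)^{M-2}}{x+y}\,dx\,dy.
\end{align}
In particular $S_0\in\QQ+\QQ_{>0}\cdot\log2$.
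\end{prop}

\begin{proof}
The space $H^0(\Pi,\OO(b,b))$ is the direct sum of the spaces $u^\alpha u'^{\alpha'}U_{(b-|\alpha|,b-|\alpha'|)}$, and this decomposition is compatible with $v_0$. Filter each $U$ by the powers of $(f,f')$. The graded pieces of $H^0(\Pi,\OO(b,b))$ are then of the form $\mathbf m\cdot H^0(Y,\OO(k))$, where $\mathbf m$ is a monomial in $u,u',f,f'$ of bidegree $(b-k_1,b-k_2)$.

Let $|\mathbf m|$ be the number of factors of $\mathbf m$. By \eqref{graded}, the filtration that $v_0$ induces on this piece is contained in the one defined by $9|\mathbf m|+\ord_\Delta$. By Lemma \ref{lift} the two agree, except possibly at the single level $\ord_\Delta=\tau(k)$. So by \eqref{RR} the mean weight of the piece is $9|\mathbf m|+\frac12\tau(k)+O(1)$.

The mean exponent of each of the $2(M-2)$ linear variables is $b/(M+1)$. That of $f$, and that of $f'$, is $b/(3(M+1))+o(b)$. This gives the first term of \eqref{S0}. The number of monomials in $u,f$ of degree $b-k_1$ is
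$$\frac{(b-k_1)^{M-2}}{3(M-2)!}+O(b^{M-3}),$$
and $h^0(E,\OO(k_1))=3k_1$ for $k_1>0$. So, as $b\to\infty$, the variables $k_1/b$ and $k_2/b$ become independent, each with density $M(M-1)x(1-x)^{M-2}$ on $[0,1]$. The mean of $\frac12\tau$ gives the second term.

By symmetry and the substitution $y=tx$, the double integral equals
$$2\int_0^1\frac{P(t)}{1+t}\,dt,\qquad P(t)=t^2\int_0^1x^4(1-x)^{M-2}(1-tx)^{M-2}dx\in\QQ[t].$$
This lies in $\QQ+2P(-1)\log2$, and $P(-1)=\int_0^1x^4(1-x^2)^{M-2}dx>0$.
\end{proof}

\subsection{An upper bound near $v_0$}
Let $v$ be a divisorial valuation of $\Sigma$. Choose a closed point of its centre, with local coordinates $s$ on $\PP^2$ and $x$ on $\Pi$. Put $A_s=a_v(s)$, taken over $\CC$, and $A_x=a_v(x)$, taken over $\CC(\PP^2)$. Both are nonnegative and independent of the choice of coordinates, and
$$A_\Sigma(v)=A_s+A_x.$$
If the centre lies in $\PP^2\times\Delta$, we use the coordinates above and set
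$$\mu=\min_{i\geq2}\frac{v(x_i)}{w_i}>0,\qquad g=A_x-A_0\mu.$$
Then $v(\mathfrak a_\lambda)\geq\lambda\mu$, and \eqref{fields} gives
\begin{align}\label{gap}
g\geq0,\qquad v(\partial/\partial x_i)\geq-w_i\mu-g.
\end{align}

\begin{prop}\label{lip}
Let $V=H^0(\Sigma,\OO(a,b,b))$ with $a,b>0$.
\begin{itemize}
\item[(1)] For every $v$,
$$\frac{\wt_v(V)}{\dim V}\leq\frac a3A_s+\frac b{M+1}A_x.$$
\item[(2)] If the centre of $v$ lies in $\PP^2\times\Delta$, then
$$\frac{\wt_v(V)}{\dim V}\leq\frac a3A_s+\sigma_b\,\mu+\frac{72\,b}{M+1}\,g.$$
\end{itemize}
\end{prop}

\begin{proof}
Part (1) follows by applying Proposition \ref{poly} to the affine coordinates of the three factors in turn. We prove (2) in three steps. Put $V'=H^0(\PP^2,\OO(a))$, and let $p\in\Delta$ be the image of the chosen point.

\emph{Step 1: The linear variables.} Adjoin to $\CC(\PP^2)$ first $\CC(\Pi_0)$, then $u$, then $u'$. By additivity $g=g_1+g_2+g_3$, where
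\begin{gather*}
g_1=a_v(x_1,\dots,x_4)-19\mu,\\
g_2=a_v(u)-9(M-2)\mu,\qquad g_3=a_v(u')-9(M-2)\mu.
\end{gather*}
All three are nonnegative by \eqref{fields}. Proposition \ref{poly}, applied to $u'$ and then to $u$, gives
\begin{align}\label{step1}
\wt_v(V)\leq\sum_{\alpha,\alpha'}\wt_v\big(V'\otimes U_{(b-|\alpha|,b-|\alpha'|)}\big)+\frac{b\dim V}{M+1}\big(a_v(u)+a_v(u')\big).
\end{align}

\emph{Step 2: Initial exponents.} Assume $x_1(p)=0$. Order the exponents $\gamma\in\mathbb N^4$ first by the weight $w\cdot\gamma$, then by $\gamma_1$, then lexicographically. Let $\Gamma$ be the set of least exponents in the expansions at $p$ of the nonzero elements of $U_k$. Then $|\Gamma|=\dim U_k$ and $\sum_{\gamma\in\Gamma}w\cdot\gamma=\wt_{v_0}(U_k)$. We claim that
\begin{align}\label{size}
|\gamma|\leq12(k_1+k_2)\quad\text{for all }\gamma\in\Gamma.
\end{align}

Let $\gamma$ be the least exponent of $\psi$, and put $\lambda=v_0(\psi)$. First,
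$$\gamma_2+\gamma_3+\gamma_4\leq\lambda\leq9\operatorname{mult}_\Delta\psi\leq9(k_1+k_2).$$
Next, $\gamma_1$ is the order at $p$ of the nonzero section defined by $\psi$ of the vector bundle $(\mathfrak a_\lambda/\mathfrak a_{\lambda+1})(k)$ on $\Delta$. The powers of $I_Y$ filter this bundle by line bundles of the form $\OO(k_1-3i_1,k_2-3i_2)(-j\Delta)|_\Delta$. Since $\Delta^2=0$, their degrees are at most $3(k_1+k_2)$. Hence $\gamma_1\leq3(k_1+k_2)$, which proves \eqref{size}.

\emph{Step 3: The Wronskian.} Take a basis $(\psi_\gamma)_{\gamma\in\Gamma}$ of $U_k$ in which $\psi_\gamma$ has least exponent $\gamma$. The matrix $(\partial^{\gamma'}\psi_\gamma(p))_{\gamma,\gamma'\in\Gamma}$ is triangular with nonzero diagonal. So $\det(\partial^{\gamma'}\psi_\gamma)$ is a unit at $p$, and it has value $0$.

Let $(\phi_i)$ be the basis of $V'$ from Lemma \ref{group}. Choose a basis of $V'\otimes U_k$ compatible with $v$ and with the subspaces $\sum_{i'\geq i}\phi_{i'}\otimes U_k$. Let $\mathcal B_i$ be the part that belongs to the $i$-th step. The derivations kill $\CC(\PP^2)$, so Lemma \ref{group} gives
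$$v\big(\det(\partial^\gamma G)_{\gamma\in\Gamma,\,G\in\mathcal B_i}\big)=\dim U_k\cdot v(\phi_i).$$
In the field $\CC(\PP^2\times\Pi_0)$ we have $v(\partial/\partial x_j)\geq-w_j\mu-g_1$ for $j\leq4$, by \eqref{fields}. Expanding the determinant and using \eqref{orders} and \eqref{size}, we find
$$\sum_{G\in\mathcal B_i}v(G)\leq\dim U_k\cdot v(\phi_i)+\mu\wt_{v_0}(U_k)+12(k_1+k_2)\dim U_k\cdot g_1.$$

We sum over $i$, insert the result in \eqref{step1} and divide by $\dim V$. By Proposition \ref{poly}, the mean weight of $V'$ is at most $\frac a3A_s$. The mean of $k_1+k_2$ is $6b/(M+1)$. The multiples of $\mu$, including those in $a_v(u)$ and $a_v(u')$, add up to $\sigma_b\mu$. What remains is $b(72g_1+g_2+g_3)/(M+1)$, and (2) follows.
\end{proof}

Part (1), applied to the pull-back of $v_0$, also shows that
\begin{align}\label{S0-small}
S_0\leq\frac{A_0}{M+1}<18.
\end{align}

\section{Construction of the Fano manifolds}

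Fix an integer $m\geq10^8$ and put $d=2(m+1-M)$. On $\Sigma$ let
$$H_0=\OO(1,1,1),\qquad H_1=\OO(2,M,M),$$
so that $-K_\Sigma=H_0+H_1$.

\subsection{The discriminant}
The ideal $\mathfrak a_9=I_Y+I_\Delta^9$ is generated in bidegree $(9,9)$, because $\Delta$ is cut out in $Y$ by forms of bidegree $(1,1)$. Hence $\mathfrak a_9^d(dM,dM)$ is globally generated on $\Pi$. We consider sections
\begin{align}\label{q}
q=s_0^{2d}\,h+s_0^{2d-1}(s_1q_1+s_2q_2)+\cdots\in H^0(\Sigma,dH_1),
\end{align}
where $h\in H^0(\Pi,\mathfrak a_9^d(dM,dM))$ and all other coefficients are arbitrary sections of $\OO(dM,dM)$. Cover $\Delta$ by finitely many of the charts of Section 4. In each of them consider the set of derivations
$$\mathcal D=\{\partial/\partial x_1\}\cup\{x_i\,\partial/\partial x_i\mid i\geq2\}.$$

\begin{lem}\label{general}
A general section of the form \eqref{q} has the following properties.
\begin{itemize}
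\item[(1)] The divisor $\{q=0\}$ is smooth.
\item[(2)] If $(s,x)\notin\{o\}\times\Delta$, then $q(s,\cdot)$ has multiplicity at most $2$ at $x$.
\item[(3)] The $2$-jets of $q_1|_\Delta$ and $q_2|_\Delta$ are linearly independent at every point of $\Delta$.
\item[(4)] For every divisorial $v$ whose centre meets one of the charts, the least of the values $v(h)$ and $v(\eta h)$, $\eta\in\mathcal D$, is $d\cdot v(\mathfrak a_9)$.
\end{itemize}
\end{lem}

\begin{proof}
The base locus of the linear system is $\{o\}\times\Delta$. Since $\Delta$ is a curve, $q_1$ and $q_2$ have no common zero on it. So (1) follows from Bertini's theorem.

Bertini's theorem also gives (2) for $s=o$. For $s\neq o$ the restriction $q(s,\cdot)$ is arbitrary. A triple point at $x$ then imposes $\binom{2M+2}2>\dim\Sigma$ conditions, which proves (2). The failure of (3) at a given point has codimension $2$, so (3) holds as well.

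For (4), note that $\mathfrak a_9$ is monomial in the chart. Pull back a smooth toric modification in the variables $x_2,\dots,x_{2M}$ on which it becomes invertible. On this model the elements of $\mathcal D$ generate the vector fields tangent to the toric boundary. Locally $h=e\tilde h$, where $e$ is a monomial generating the pull-back of $\mathfrak a_9^d$. By Bertini's theorem, $\{\tilde h=0\}$ is smooth and transversal to all boundary strata. So at each point either $\tilde h$ or some $\eta\tilde h$ is a unit. As $\eta e/e$ is regular, $h$ and the $\eta h$ generate the ideal $(e)$.
\end{proof}

We fix such a $q$ from now on.

\begin{lem}\label{order-q}
Let $v$ be a divisorial valuation of $\Sigma$.
\begin{itemize}
\item[(1)] If the centre of $v$ is not contained in $\{o\}\times\Delta$, then $v(q)\leq2A_x$.
\item[(2)] If it is contained in $\{o\}\times\Delta$, and $t=\min\{v(s_1),v(s_2)\}$, then
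$$v(q)\leq\min\{t,9d\mu\}+2g.$$
\end{itemize}
\end{lem}

\begin{proof}
(1) Take a closed point of the centre outside $\{o\}\times\Delta$. By Lemma \ref{general} (2), some derivative of $q$ along $\Pi$ of order at most $2$ is a unit there. By \eqref{fields}, each derivation lowers the value by at most $A_x$.

(2) Set $s_0=1$ and write $q=h+s_1Q_1+s_2Q_2$, with $Q_i=q_i$ over $o$. The elements of $\mathcal D$ preserve each $\mathfrak a_\lambda$, and they have order at least $-g$ by \eqref{gap}.

\emph{Case 1: $t<9d\mu$.} Write $\partial_1=\partial/\partial x_1$. By Lemma \ref{general} (3), the three functions $s_1\partial_1^jQ_1+s_2\partial_1^jQ_2$, $j=0,1,2$, generate the ideal $(s_1,s_2)$ at the chosen point. So one of them has value $t$. As $v(\partial_1^jh)\geq9d\mu>t$, we get $v(\partial_1^jq)=t$ for this $j$. Hence $v(q)\leq t+2g$.

\emph{Case 2: $t\geq9d\mu$.} We have $v(\mathfrak a_9)=9\mu$. By Lemma \ref{general} (4), there is an $\eta\in\mathcal D\cup\{{\rm id}\}$ with $v(\eta h)=9d\mu$. Let $\mathbf e=\sum_iw_ix_i\,\partial/\partial x_i$ be the weighted Euler field. Since $\eta h\in\mathfrak a_{9d}$,
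$$\mathbf e\eta q\equiv9d\cdot\eta h\mod\ \mathfrak a_{9d+1}+(s_1,s_2)\,\mathfrak a_1.$$
The ideal on the right has value at least $(9d+1)\mu$. Hence $v(\mathbf e\eta q)=9d\mu$, and $v(q)\leq9d\mu+2g$.
\end{proof}

\subsection{The double cover}
Let $T=\PP(\OO^{\oplus m}\oplus H_1)\to\Sigma$ be the bundle of one-dimensional quotients. Its tautological class $\xi$ is globally generated, and $-K_T=(m+1)\xi+H_0$. The summands give fibre coordinates $y_1,\dots,y_m\in H^0(T,\xi)$ and $z\in H^0(T,\xi-H_1)$. Put
$$B=\{y_1^d+\dots+y_m^d+q\,z^d=0\}\in|d\xi|.$$
This divisor is clearly smooth where $y\neq0$. Along $y=0$ it is smooth by Lemma \ref{general} (1). Let
$$\pi:X\to T$$
be the double cover branched along $B$. Then $X$ is smooth of dimension $n=m+2M+2=m+502$, and
$$-K_X=\pi^*L,\qquad L=M\xi+H_0.$$
Since $L$ is ample, $X$ is a Fano manifold.

Let $P_j$ be the space of forms of degree $j$ in $y$. Then
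\begin{align}\label{sections}
H^0(T,kL)=\bigoplus_{i=0}^{kM}P_{kM-i}\cdot z^i\cdot H^0\big(\Sigma,\OO(k+2i,\,k+Mi,\,k+Mi)\big).
\end{align}
The space $H^0(T,kL-\frac d2\xi)$ has the same description with $kM$ replaced by $kM-\frac d2$, and hence the same asymptotic averages. As $k\to\infty$, the variable $i/k$ is distributed on $[0,M]$ with density proportional to
\begin{align}\label{density}
p(x)=(M-x)^{m-1}(1+2x)^2(1+Mx)^{2M}.
\end{align}
Its mean $\beta$ is a rational number. Put
$$\lambda_1=1+2\beta,\qquad\lambda_2=1+M\beta,\qquad\rho=\frac{M-\beta}m.$$
After division by $k$, these are the limits of the mean degree on $\PP^2$, the mean degree on each $\PP^M$, and the mean exponent of each $y_j$ in \eqref{sections}. Finally, set
\begin{align}\label{delta-star}
\delta_*=\frac{18d+27M-26}{6d\lambda_1+\lambda_2S_0+9(M-\beta)},
\end{align}
$$\theta=1-\frac{\delta_*\lambda_1}3,\qquad\kappa=\frac12-(1-\delta_*\rho)\frac md=\frac{1-M+\delta_*(M-\beta)}d.$$
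The definition of $\delta_*$ is equivalent to
\begin{align}\label{balance}
9d\kappa=18d\,\theta+(A_0-\delta_*\lambda_2S_0).
\end{align}
The following inequalities are checked in the Appendix.

\begin{lem}\label{numbers}
We have $0<\beta<10^{-5}$, $2<\delta_*<3/\lambda_1$ and $0<\kappa<10^{-2}$. Moreover,
$$\delta_*\rho<\frac12,\qquad\frac{72\,\delta_*\lambda_2}{M+1}<\frac9{10},\qquad\delta_*\lambda_2S_0<A_0.$$
\end{lem}

\section{The stability threshold of $X$}

\begin{theo}\label{exact}
We have $\delta(X)=\delta_*$, and the infimum is attained by a divisorial valuation.
\end{theo}

The morphism $X\to\Sigma$ is smooth outside
$$C=\pi^{-1}\{y_1=\dots=y_m=q=0\},$$
which lies in the ramification divisor. We treat valuations separately according to whether their centre lies in $C$.

\subsection{Centres not contained in $C$}

\begin{prop}\label{away}
If the centre of a divisorial valuation $w$ of $X$ is not contained in $C$, then $A_X(w)\geq\frac3{\lambda_1}S_{-K_X}(w)$.
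\end{prop}

\begin{proof}
Take a closed point $x\notin C$ in the centre. Choose a complete flag on $T$ through $\pi(x)$ as follows. First cut by linear subspaces in the three factors of $\Sigma$, starting with $\PP^2$, until the fibre $\PP^m$ is reached. Then cut by general hyperplanes of the fibre through $\pi(x)$. The preimages of the positive-dimensional members are smooth at $x$, and together with $x$ they form a flag on $X$. We estimate the mean components of the associated lexicographic valuation $\nu$ on $H^0(X,-kK_X)$.

The divisor $B$ meets the line of the flag in $d$ distinct points. So the preimage of the line is an integral curve, on which $1$ and $\zeta$ are independent over the function field of the line. Hence the first $n-1$ components of $\nu$ are compatible with the decomposition \eqref{eigen}, and their asymptotic means can be computed on \eqref{sections}. Divided by $k$, the means of the first two components tend to $\lambda_1/3$, and those of the next $2M$ tend to $\lambda_2/(M+1)$.

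A fixed monomial on $\Sigma$ occurs in \eqref{sections} exactly for $i$ in some range $i_0\leq i\leq kM$. The corresponding graded piece is $z^{i_0}H^0(\PP^m,\OO(j))$, with $j=kM-i_0$. On it, each of the next $m-1$ components has mean $j/(m+1)\leq kM/(m+1)$. The degree left on the line has mean $i_0+2j/(m+1)$, and the last component of $\nu$ on $X$ is at most twice that degree. Since $i_0\leq i$, the mean of the last component, divided by $k$, is at most $2\beta+4M/(m+1)+o(1)$.

The largest of these bounds is $\lambda_1/3$. We conclude by Lemma \ref{flag}.
\end{proof}

\subsection{Centres contained in $C$}

\begin{prop}\label{near}
If the centre of a divisorial valuation $W$ of $T$ is contained in $\pi(C)$, then $A_T(W)-\frac12W(B)\geq\delta_*S_L(W)$.
\end{prop}

\begin{proof}
Let $v$ be the restriction of $W$ to $\CC(\Sigma)$. It is nontrivial, since $v(q)>0$. We work in the chart $z=1$, where $B$ has the equation $\sum y_j^d+q$. Put $A_y=a_W(y)$, taken over $\CC(\Sigma)$. Then $A_T(W)=A_y+A_s+A_x$.

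\emph{Step 1: The fibre variables.} We claim that
\begin{align}\label{fermat}
(1-\delta_*\rho)A_y-\tfrac12W(B)\geq-\kappa\,v(q).
\end{align}
Let $b=\min_jW(y_j)$, say $b=W(y_1)$. By \eqref{fields}, $A_y\geq mb$, and the derivation $y_1\partial/\partial y_1$ has order at least $mb-A_y$. This derivation sends the equation of $B$ to $d\cdot y_1^d$. Hence $W(B)\leq db+(A_y-mb)$.

If $db\leq v(q)$, the left side of \eqref{fermat} is at least
$$-\kappa db+(\tfrac12-\delta_*\rho)(A_y-mb)\geq-\kappa\,v(q).$$
If $db>v(q)$, then $W(B)=v(q)$ and $A_y\geq\frac mdv(q)$, which again gives \eqref{fermat}.

\emph{Step 2: The centre of $v$ is not contained in $\{o\}\times\Delta$.} Apply Proposition \ref{poly} to \eqref{sections}, and then apply Proposition \ref{lip} (1). In the limit we get
$$S_L(W)\leq\rho A_y+\frac{\lambda_1}3A_s+\frac{\lambda_2}{M+1}A_x.$$
By \eqref{fermat}, Lemma \ref{order-q} (1) and Lemma \ref{numbers},
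$$A_T(W)-\tfrac12W(B)-\delta_*S_L(W)\geq\theta A_s+\Big(1-\frac{\delta_*\lambda_2}{M+1}-2\kappa\Big)A_x\geq0.$$

\emph{Step 3: The centre of $v$ is contained in $\{o\}\times\Delta$.} This time we use Proposition \ref{lip} (2). As $\sigma_j/j\to S_0$,
$$S_L(W)\leq\rho A_y+\frac{\lambda_1}3A_s+\lambda_2S_0\,\mu+\frac{72\lambda_2}{M+1}\,g.$$
Recall that $A_x=A_0\mu+g$, and note that $A_s\geq2t$ by \eqref{fields}. Put $e=\min\{t,9d\mu\}$. By \eqref{fermat} and Lemma \ref{order-q} (2),
\begin{align*}
&A_T(W)-\tfrac12W(B)-\delta_*S_L(W)\\
&\qquad\geq2\theta t+(A_0-\delta_*\lambda_2S_0)\mu-\kappa e+\Big(1-\frac{72\delta_*\lambda_2}{M+1}-2\kappa\Big)g.
\end{align*}
By Lemma \ref{numbers}, the coefficients of $t$, $\mu$ and $g$ are positive. So the right side is at least
$$\Big(2\theta+\frac{A_0-\delta_*\lambda_2S_0}{9d}-\kappa\Big)e,$$
and this vanishes by \eqref{balance}.
\end{proof}

\subsection{The minimizer}

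\begin{proof}[Proof of Theorem \ref{exact}]
Propositions \ref{away}, \ref{near} and \ref{cover}, together with $\delta_*<3/\lambda_1$, show that $\delta(X)\geq\delta_*$.

Let $W_*$ be the monomial extension of $v_0$ to $\CC(T)$ that gives the weight $9d$ to $s_1,s_2$ and the weight $9$ to $y_1,\dots,y_m$. It is divisorial, and $W_*(B)\geq9d$. Let $w_*$ be an extension of $W_*$ to $\CC(X)$. Then
$$A_X(w_*)\leq18d+A_0+9m-\tfrac92d=18d+27M-26.$$
Both summands of \eqref{eigen} have bases whose elements are products of a monomial in $s,y,z$ with a member of a $v_0$-compatible basis on $\Pi$. Their mean values give
$$S_{-K_X}(w_*)\geq2\cdot9d\cdot\frac{\lambda_1}3+\lambda_2S_0+9m\rho.$$
The right side is the denominator of \eqref{delta-star}. Thus $A_X(w_*)/S_{-K_X}(w_*)\leq\delta_*$, and equality holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=n-502$. By Theorem \ref{exact} and Lemma \ref{numbers}, $2<\delta(X)<3$. Every term in \eqref{delta-star} other than $S_0$ is rational, and $\lambda_2>0$. So $1/\delta(X)\in\QQ+\QQ_{>0}\cdot\log2$ by Proposition \ref{log2}. Finally, $\log2$ is transcendental by the Hermite--Lindemann theorem.
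\end{proof}

\begin{rem}
The number $S_{-K_X}(w_*)$ is irrational. Hence the graded ring associated with $w_*$ on the anticanonical ring of $X$ is not finitely generated, although $w_*$ is divisorial and computes $\delta(X)$.
\end{rem}

\section{Appendix: Proof of Lemma \ref{numbers}}

The density \eqref{density} satisfies $p'\leq-cp$ on $[0,M]$, where
$$c=\frac{m-1}M-4-2M^2>10^5.$$
Since $p(M)=0$, integration by parts gives $\int p=-\int xp'\geq c\int xp$. Hence $0<\beta<10^{-5}$, and so $\lambda_1<1.00002$ and $\lambda_2<1.003$.

The inequality $\delta_*<3/\lambda_1$ is equivalent to
$$\lambda_1(27M-26)<3\lambda_2S_0+27(M-\beta).$$
Here the left side is less than $6725$ and the right side is greater than $6749$. By \eqref{S0-small}, the denominator of \eqref{delta-star} is less than $6.001\,d+2269$. Since $d>10^8$, we get $\delta_*>2$.

From $2<\delta_*<3$ it follows that $0<\kappa<501/d<10^{-2}$ and $\delta_*\rho<750/m<\frac12$. Also
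$$\frac{72\,\delta_*\lambda_2}{M+1}<\frac{216\cdot1.003}{251}<\frac9{10}.$$
Finally, $\delta_*\lambda_2S_0<55<A_0$ by \eqref{S0-small}. \qed

\end{document}
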